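# Kopczyński's conjecture holds for Borel objectives and fails in general

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kopczyński conjectured that prefix-independent objectives admitting positional strategies on all arenas are closed under finite and countable unions. This was known up to the class $\mathbf\Pi^0_3$. We prove it for all Borel objectives, and also for analytic and for coanalytic ones. We show in ZFC that it fails without a definability assumption, already for two objectives. We also characterise the analytic prefix-independent positional objectives by countable well-ordered graphs, and we prove product bounds on the memory of unions.

## 1. Introduction

How much memory does a player need to win an infinite game? For Muller objectives the exact answer is read off the Zielonka tree. This was shown for pure strategies by Dziembowski, Jurdziński and Walukiewicz [DJW], and for randomised strategies by Horn [Hor]. For general objectives, a basic question about memoryless strategies has remained open.

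An objective is *positional* if, on every arena where Eve can win it, she can win it without memory.

**Kopczyński's conjecture** [Kop, Conjecture 7.1]. *Prefix-independent positional objectives are closed under finite and countable unions.*

The difficulty is that the disjunct which holds may depend on the whole play. The randomised analogue is false. Both "$a$ and $b$ occur infinitely often" and "$c$ occurs finitely often" admit memoryless randomised strategies, but Horn's formula gives two memory states for their union.

### Previous results

The conjecture has been proved for:

- countable unions of $\mathbf\Sigma^0_2$ objectives with a neutral letter, by Ohlmann and Skrzypczak [OS];
- finite unions of Boolean combinations of $\mathbf\Sigma^0_2$ objectives, in games with colourless edges, by Casares and Ohlmann [CO2];
- "colour-increasing" unions, by Casares, Ohlmann, Skrzypczak and Walukiewicz [COSW];
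- countable unions of $\mathbf\Pi^0_3$ objectives, by Sun [Sun].

Kozachinskiy [Koz] refuted the variant in which only finite arenas are considered. To my knowledge, no counterexample was known for arbitrary arenas.

### New results

We write *$\varepsilon$-positional* when arenas may have colourless edges.

**Theorem A.** *Let $W_0,W_1,\dots$ be prefix-independent positional objectives over any alphabet. Their union is positional in each of the following cases:*

1. *all $W_i$ are analytic (in particular, if all are Borel);*
2. *all $W_i$ are coanalytic;*
3. *all $W_i$ with $i\ge1$ are Borel, and $W_0$ is arbitrary.*

*The same holds with "$\varepsilon$-positional" in place of "positional".*

By case 3, a counterexample with two objectives needs both to be non-Borel. Such a counterexample exists.

**Theorem B.** *There are two prefix-independent $\varepsilon$-positional objectives over a countable alphabet whose union is not positional. On some countable arena, Eve wins the union but cannot do so with finite memory, even using randomisation.*

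An *ordered $C$-graph* $U$ is a graph with a well-order on its vertices and with edges coloured in $C$. A *run* is an infinite sequence of edges in which each edge starts at or below the target of the previous one. Let $L(U)$ be the set of words having a suffix that labels a run.

**Theorem C.** *Let $C$ be countable. An objective $W\subseteq C^\omega$ is analytic, prefix-independent and $\varepsilon$-positional if and only if $W=L(U)$ for a countable ordered $C$-graph $U$. Over a countably infinite alphabet, such objectives include Borel sets of arbitrarily high rank and analytic-complete sets.*

The corresponding characterisation in [OS] covers $\mathbf\Sigma^0_2$ and requires history-determinism. The most complex prefix-independent positional objective previously known to me is $\mathbf\Sigma^0_4$-complete [Sun].

Casares and Ohlmann [CO1] conjectured that the memory of a union is at most the product of the memories. They proved this for Boolean combinations of $\mathbf\Sigma^0_2$ sets [CO2].

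**Theorem D.** *Let $W_1,W_2$ be prefix-independent.*

1. *If they are analytic, with chromatic memory at most $k_1$ and $k_2$, then $W_1\cup W_2$ has chromatic memory at most $k_1k_2$.*
2. *Assume that a measurable cardinal exists. If they are Borel over a countable alphabet, with memory at most $k_1$ and $k_2$, then $W_1\cup W_2$ has memory at most $k_1k_2$.*

Everything except D(2) is proved in ZFC.

We use the definition of positionality of [Ohl, OS, COSW, Sun]. Kopczyński's own definition also demands determinacy. For Borel objectives the two agree, by Borel determinacy. Theorem B concerns only the definition without determinacy.

### Method and credit

The main new ingredient is the selection theorem of Section 3. It attaches to each history an infinite record, in the spirit of latest appearance records and Safra's construction, and selects at each vertex the history with the least record.

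Lemma 2 is Sun's splicing lemma [Sun, Lemma 3.3]. Sun also uses decreasing chains of cuts, obtained from a $\mathbf\Pi^0_3$ presentation, for both well-foundedness and acceptance. Our records extract such chains from arbitrary nondeterministic runs, and this removes the bound on Borel rank.

Lemma 5 adapts Ohlmann's subset-choice game [Ohl]. The devices that avoid colourless edges, in Lemma 5 and at the end of Section 5, are those of [Sun, Section 4]. Proofs of all these steps are included.

## 2. Definitions

Graphs are directed and of any cardinality. They may have parallel edges and sinks.

An *arena* is a graph without sinks, with edges coloured in a set $C$ and vertices divided between Eve and Adam. An *$\varepsilon$-arena* may also have colourless edges, called $\varepsilon$-edges, but no infinite path of them. We write $\mathrm{col}(\pi)$ for the word of colours on a path $\pi$. Some papers allow infinite colourless paths and award them to a fixed player. Theorem A covers that convention by treating $\varepsilon$ as a colour.

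An *objective* is a set $W\subseteq C^\omega$. It is *prefix-independent* if $uw\in W\iff w\in W$ for all finite words $u$. A strategy of Eve *wins* from a vertex if every play from that vertex consistent with it has its colour word in $W$. A *positional* strategy fixes one outgoing edge at each vertex of Eve. The objective is *positional* (*$\varepsilon$-positional*) if, in every arena ($\varepsilon$-arena), Eve wins positionally from every vertex from which she wins.

For a prefix-closed set $Q$ of finite paths, $Q_v$ denotes those ending in $v$, and $[Q]$ denotes the infinite paths with all prefixes in $Q$. We write $q|t$ for the prefix of length $t$. The *tree* of a strategy is the set of finite plays from the initial vertex that are consistent with it.

For a discrete set $D$, a set $B\subseteq D^\omega$ is *analytic* if there is a prefix-closed set $T\subseteq\bigcup_n D^n\times\mathbb N^n$ with
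$$B=\{w:\exists f\in\mathbb N^\omega\ \forall n\ (w|n,f|n)\in T\}.$$
We call $T$ a *tree for $B$*. Analytic sets include the Borel sets and are closed under continuous preimages. Their complements are *coanalytic*.

A *graph over $G$* is a graph $U$ with a morphism to $G$. The vertices of $U$ over $v$ form the *fibre* $U_v$. We call $U$ *ordered* if each fibre is well-ordered. A *run* over a path $e_0e_1\dots$ of $G$ is a sequence of edges $a_t$ over $e_t$ with
$$\mathrm{target}(a_t)\ge\mathrm{source}(a_{t+1})\quad\text{for all }t.$$
We say that $U$ *accepts* a path if some suffix of it has a run.

## 3. The selection theorem

**Theorem 1.** *Let $U$ be an ordered graph over $G$, and let $Q$ be a prefix-closed set of finite paths of $G$ with a common origin. For each $q\in Q$, let $X_q$ be a countable subset of the fibre over the end of $q$. Assume:*

> **(H)** *Every $h\in[Q]$ has a suffix with a run $(a_t)_{t\ge t_0}$ such that $\mathrm{source}(a_t)\in X_{h|t}$ for all $t\ge t_0$.*

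*Then one can choose $s(v)\in Q_v$, for each $v$ with $Q_v\neq\emptyset$, so that $U$ accepts every path $v_0\xrightarrow{e_0}v_1\xrightarrow{e_1}\cdots$ satisfying $s(v_t)e_t\in Q$ for all $t$.*

### 3.1 Cuts

A *cut* is a downward-closed subset of a fibre. The cuts of a fibre are well-ordered by inclusion. Write ${\downarrow}x=\{y:y\le x\}$.

For a cut $c\subseteq U_v$ and an edge $e$ leaving $v$, let $c\cdot e$ be the downward closure of the targets of those edges over $e$ whose source is in $c$. We say that $(c,e)$ *flashes* if
$$({\downarrow}x)\cdot e=c\cdot e\quad\text{for some }x\in c.$$
Here $c\cdot e$ may be empty. We need two facts.

- **(F1)** $({\downarrow}x,e)$ always flashes.
- **(F2)** If $(c,e)$ does not flash and $c'\subsetneq c$ is a cut, then $c'\cdot e\subsetneq c\cdot e$.

For (F2), take $x\in c\setminus c'$. Then $c'\cdot e\subseteq({\downarrow}x)\cdot e\subsetneq c\cdot e$.

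**Lemma 2.** *Let $e_0e_1\dots$ be a path, and let $(\gamma_t)_{t\ge t_0}$ be nonempty cuts with $\gamma_{t+1}\subseteq\gamma_t\cdot e_t$. Suppose that for infinitely many $t$, the inclusion is strict or $(\gamma_t,e_t)$ flashes. Then the path is accepted.*

*Proof.* At each such time $t$ there is $x_t\in\gamma_t$ with $\gamma_{t+1}\subseteq({\downarrow}x_t)\cdot e_t$. For a flash this is immediate. For a strict inclusion, take $z\in(\gamma_t\cdot e_t)\setminus\gamma_{t+1}$ and choose $x_t\in\gamma_t$ with $z\in({\downarrow}x_t)\cdot e_t$.

At the remaining times, work backwards from the next such time, choosing $x_t\in\gamma_t$ with $x_{t+1}\in({\downarrow}x_t)\cdot e_t$. Now for every $t\ge t_0$, some edge over $e_t$ has source at most $x_t$ and target at least $x_{t+1}$. These edges form a run. ∎

### 3.2 Records

For $q\in Q$, enumerate $\{{\downarrow}x:x\in X_q\}\cup\{\emptyset\}$ as $d_{q,0},d_{q,1},\dots$, allowing repetitions. Fix a bijection $j\mapsto(b_j,n_j)$ from $\mathbb N$ to $\mathbb N^2$ with $b_j\le j$.

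*Tracker $j$* follows the $n_j$-th cut available at time $b_j$. Formally, for $q=e_0\dots e_{\ell-1}\in Q$, put
$$c_j(q)=\begin{cases}d_{q|b_j,\,n_j}\cdot e_{b_j}\cdots e_{\ell-1}&\text{if }\ell\ge j,\\ \emptyset&\text{otherwise.}\end{cases}$$
Thus $c_j(qe)=c_j(q)\cdot e$ whenever $|q|\ge j$. Tracker $j$ *flashes at step $t<\ell$ of $q$* if $(c_j(q|t),e_t)$ flashes.

Let $p_j(q)=q|t$, where $t$ is least such that

- $t\ge\min(j,|q|)$, and
- no tracker $i<j$ flashes at any step $\ge t$ of $q$.

Then $p_j(q)$ is a prefix of $p_{j+1}(q)$. Also, $|p_j(q)|<j$ implies $p_j(q)=q$.

Fix a well-order $\prec_j$ of $Q$ that lists first the paths of length at least $j$, then those of length $j-1$, then those of length $j-2$, and so on. The *record* of $q$ is
$$R(q)=\bigl(p_0(q),\,c_0(q),\,p_1(q),\,c_1(q),\dots\bigr).$$
Records of paths with the same endpoint are compared lexicographically, using $\prec_j$ for $p_j$ and inclusion for $c_j$.

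The next lemma is the only place where (H) is used.

**Lemma 3.** *Let $q_0,q_1,\ldots\in Q$. Suppose that for each $j$, the sequence $(p_j(q_n))_n$ is eventually constant, with a value $g_j$ of length at least $j$. Then there are indices $k_0,k_1,\dots$ such that, for each $i$,*
$$c_{k_{i+1}}(q_n)\subsetneq c_{k_i}(q_n)\quad\text{for all sufficiently large }n.$$

*Proof.* Each $g_j$ is a prefix of $g_{j+1}$, so their union is a path $h\in[Q]$. Each prefix of $h$ is a prefix of almost all $q_n$.

Take the run given by (H) for $h$, and let $x_t=\mathrm{source}(a_t)$. For $t\ge t_0$, let $k(t)$ be an index $j$ with $b_j=t$ and $d_{h|t,n_j}={\downarrow}x_t$. Following the run shows that
$$x_{t'}\in c_{k(t)}(h|t')\quad\text{for all }t'\ge k(t).$$

Fix $t\ge t_0$. Put $k=k(t)$ and $t'=|g_{k+1}|$, so that $t'>k\ge t$. For large $n$, the path $q_n$ extends $h|(t'+1)$, has length at least $k(t')$, and satisfies $p_{k+1}(q_n)=g_{k+1}$. The last condition implies that tracker $k$ does not flash at any step $\ge t'$ of $q_n$.

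By (F1) at step $t'$, the cut $c_k(h|t')$ differs from ${\downarrow}x_{t'}$. Since it contains $x_{t'}$, we get
$${\downarrow}x_{t'}\subsetneq c_k(h|t').$$
By (F2), strict inclusion persists along the rest of $q_n$. Hence $c_{k(t')}(q_n)\subsetneq c_{k(t)}(q_n)$ for large $n$. Iterating $t\mapsto t'$ gives the indices. ∎

### 3.3 Proof of Theorem 1

**Each nonempty $Q_v$ has a path with least record.** Otherwise there are $q_n\in Q_v$ with strictly decreasing records. Each coordinate ranges over a well-order, so by induction each coordinate is eventually constant.

If the eventual value of some $p_j$ had length less than $j$, then $q_n$ itself would be eventually constant, which is impossible. So Lemma 3 applies. The eventual values of $c_{k_0},c_{k_1},\dots$ then form an infinite strictly decreasing sequence of cuts of $U_v$, a contradiction.

Let $s(v)$ be a path in $Q_v$ with least record.

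**The selection has the required property.** Take a path as in the theorem and put $q_t=s(v_t)$. By minimality,
$$R(q_{t+1})\le R(q_te_t).\tag{1}$$
Suppose the path is not accepted. We show by induction on $j$ that the following hold for all sufficiently large $t$:

- $(a_j)$: $p_j(q_{t+1})=p_j(q_te_t)=p_j(q_t)$, and this path has length at least $j$;
- $(b_j)$: $c_j(q_{t+1})=c_j(q_te_t)$, and $(c_j(q_t),e_t)$ does not flash.

Assume both statements for all $i<j$, and let $t$ be large. The two records in (1) agree before the coordinate $p_j$, so $p_j(q_{t+1})\preceq_j p_j(q_te_t)$. No tracker $i<j$ flashes at the last step of $q_te_t$. There are two cases.

- If $|q_t|\ge j$, then $p_j(q_te_t)=p_j(q_t)$.
- If $|q_t|<j$, then $p_j(q_te_t)=q_te_t\prec_j q_t=p_j(q_t)$.

So $p_j(q_t)$ is eventually nonincreasing in a well-order, hence eventually constant. In particular the second case eventually stops occurring. This proves $(a_j)$.

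Now (1) gives, for large $t$,
$$c_j(q_{t+1})\subseteq c_j(q_te_t)=c_j(q_t)\cdot e_t.$$
If these cuts become empty, they stay empty and $(b_j)$ holds. Otherwise $(b_j)$ follows from Lemma 2, since the path is not accepted. This completes the induction.

By the statements $(a_j)$, Lemma 3 applies to $(q_t)$. Choose $T_0<T_1<\cdots$ so that for all $t\ge T_i$, both $(a_{k_i})$ and $(b_{k_i})$ hold and $c_{k_{i+1}}(q_t)\subsetneq c_{k_i}(q_t)$. Put
$$\gamma_t=c_{k_i}(q_t)\quad\text{for }T_i\le t<T_{i+1}.$$
These cuts are nonempty. They satisfy $\gamma_{t+1}\subseteq\gamma_t\cdot e_t$, with strict inclusion whenever $t+1=T_{i+1}$. By Lemma 2 the path is accepted, a contradiction. ∎

**Corollary 4.** *If $U$ is a countable ordered $C$-graph, then $L(U)$ is $\varepsilon$-positional.*

*Proof.* Given an $\varepsilon$-arena, put a copy of the vertices of $U$ over each vertex. Over a coloured edge put the edges of $U$ of that colour. Over an $\varepsilon$-edge put all edges $x\to x$. A path is accepted exactly when its colour word is in $L(U)$.

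Apply Theorem 1 to the tree $Q$ of a winning strategy $\tau$, with $X_q$ the whole fibre. Let Eve play $\tau(s(v))$ at $v$, and arbitrarily if $Q_v=\emptyset$. By induction, every resulting play satisfies $s(v_t)e_t\in Q$ for all $t$. It is therefore winning. ∎

## 4. From positionality to well-orders

Sections 4 and 5 can be read with either convention on $\varepsilon$-edges. The auxiliary arenas have $\varepsilon$-edges only if the given arena does.

A set of vertices is *independent* if no edge, including a loop, has both ends in it.

**Lemma 5.** *Let $W\neq\emptyset$ be prefix-independent and positional. Let $A$ be an arena, and let $I$ be a finite union of independent sets of its vertices. Let $H$ be a graph over $A$ all of whose infinite paths have colour words in $W$. Then the fibres of $H$ over $I$ can be well-ordered so that every run has its colour word in $W$. In the other fibres, "$\ge$" is read as equality.*

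*Proof.* Suppose first that $I$ is independent. We build an auxiliary arena. Adam's vertices are the vertices of $H$ not over $I$. Eve's vertices are the nonempty sets $S$ of edges of $H$ that all leave the same fibre over $I$. Each edge $a:x\to y$ of $H$ gives the following edges, coloured like $a$:

- if $x$ is over $I$ (so $y$ is not), an edge $S\to y$ for every $S\ni a$;
- if $y$ is over $I$, an edge $x\to S$ for every $S$ containing an edge that leaves $y$;
- otherwise, an edge $x\to y$.

Give each Adam vertex an extra edge to a ray spelling a word of $W$. Add an initial Adam vertex with an edge to every vertex. These extra edges have arbitrary colours. There is no infinite $\varepsilon$-path, because it would project to one in $A$.

Eve wins this game. When Adam enters $S$ using $a:x\to y$, she chooses an edge of $S$ that leaves $y$. Every play then enters the ray or follows a path of $H$.

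So she has a positional winning strategy, which is a choice function $f(S)\in S$. Every infinite path consistent with $f$ is winning, since Adam can start anywhere.

For $v\in I$, well-order the edges leaving $H_v$ by transfinitely repeating the following step: the next edge is $f$ of the set of remaining edges. Then
$$f(\{b:b\ge a\})=a\quad\text{for every such edge }a.$$
For $y\in H_v$, let $D(y)$ be the downward closure of the set of edges leaving $y$. These sets are well-ordered by inclusion. Well-order $H_v$ so that $y'\le y$ implies $D(y')\subseteq D(y)$.

Consider a run $a_0a_1\dots$. If $y=\mathrm{target}(a_t)$ is over $I$, then $a_{t+1}\in D(y)$. Hence $S=\{b:b\ge a_{t+1}\}$ contains an edge leaving $y$. Adam may move to $S$, and $f$ then chooses $a_{t+1}$. The run thus yields a path consistent with $f$, so its colour word is in $W$.

In general, partition $I$ into independent sets $I_1,\dots,I_n$. Order the fibres over $I_1$ as above. Whenever $x\to y$ is an edge and $y'<y$, add an edge $x\to y'$ over the same edge of $A$. All infinite paths of the enlarged graph still have colour words in $W$. Repeat with $I_2,\dots,I_n$. Every run of $H$ then yields a path of the final graph with the same colours. ∎

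## 5. Proof of Theorem A

Discard the empty objectives and put $W=\bigcup_iW_i$.

**Lemma 6.** *If $Q$ is the tree of a strategy winning $W$, then $[Q]=\bigcup_iB_i$ for analytic sets $B_i$ with $\mathrm{col}(B_i)\subseteq W_i$.*

*Proof.* The map $\mathrm{col}$ is continuous on the closed set $[Q]$. Let $P_i=\{h\in[Q]:\mathrm{col}(h)\in W_i\}$.

In case 1, take $B_i=P_i$. In case 3, take $B_i=P_i$ for $i\ge1$, and take the Borel set $B_0=[Q]\setminus\bigcup_{i\ge1}P_i$.

In case 2, let $T_i$ be a nonempty tree for $[Q]\setminus P_i$. For $h\in[Q]$ put $T_i(h)=\{u:(h|n,u)\in T_i\text{ for }n=|u|\}$. This tree is well-founded exactly when $h\in P_i$.

Let $B_i$ consist of those $h\in[Q]$ such that, for every $j$, some map $T_i(h)\to T_j(h)$ preserves strict extension. This set is analytic, since the sequence of maps can be coded in $\mathbb N^\omega$ and the condition on it is closed. For every $h$ some $T_j(h)$ is well-founded, so $B_i\subseteq P_i$. Finally, a well-founded tree maps in this way into every tree that is ill-founded or has at least the same rank. So $h\in B_i$ whenever $T_i(h)$ is well-founded of least rank. ∎

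**Proposition 7.** *Suppose that the set $V_E$ of Eve's vertices is a finite union of independent sets. If Eve wins $W$ from a vertex, she wins positionally from it.*

*Proof.* By adding a fresh initial vertex, we may assume that the game starts in $V_E$. Let $\tau$ be a winning strategy with tree $Q$, and take the sets $B_i$ from Lemma 6.

Let $H_i$ be a tree for $B_i$, restricted to pairs $(q,u)$ with $q\in Q$. It is a graph over the arena, with edges $(q,u)\to(qe,un)$ over $e$. By prefix-independence, its infinite paths have colour words in $W_i$. Order its fibres over $V_E$ by Lemma 5.

Let $G$ have vertex set $V_E$. Its edges are the nonempty arena paths from $V_E$ to $V_E$ with no interior vertex in $V_E$. Define an ordered graph $U$ over $G$ by taking ordered sums of fibres:
$$U_v=(H_0)_v+(H_1)_v+\cdots.$$
The edges of $U$ over $e$ are the paths over $e$ in the graphs $H_i$. Along a run of $U$, the index $i$ never increases, so it is eventually constant. By Lemma 5, every accepted path has its colour word in $W$.

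Let $Q'$ consist of the paths of $Q$ that end in $V_E$, read as paths of $G$. Let $X_q$ consist of all vertices of the form $(q,u)$ in all the $H_i$. This set is countable, and (H) holds because the $B_i$ cover $[Q]$.

Apply Theorem 1, and let Eve play $\tau(s(v))$ at $v$. Cut a resulting play at its visits $v_0,v_1,\dots$ to $V_E$. By induction, the pieces $e_t$ satisfy $s(v_t)e_t\in Q'$.

If there are infinitely many visits, the play is accepted and hence winning. Otherwise let $v$ be the last one, and let $\pi$ be the rest of the play. Then $s(v)\pi\in[Q]$, so the play is winning by prefix-independence. ∎

It remains to reduce an arbitrary arena to this case.

**Removing Eve's loops.** Call a colour $a$ *bad* if $a^\omega\notin W$. We first show:

> $(*)$ If $w\in W$, and $w'$ is obtained by deleting some occurrences of bad colours, then $w'$ is infinite and belongs to $W$.

Let $w\in W_i$. Take a path spelling $w'$, add a loop of each bad colour at each vertex, and give all vertices to Eve. She wins $W_i$ by spelling $w$, so she wins positionally. A positional winning play cannot take a loop, since it would repeat that loop forever. This proves $(*)$.

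Now consider a game won by Eve. If one of her vertices has a loop that is not bad, keep only that edge there and hand the vertex to Adam. Eve still wins, say by $\tau$.

By $(*)$, $\tau$ never takes infinitely many bad loops in a row. In particular, it never visits an Eve vertex whose edges are all loops. Hand those vertices to Adam, and delete all loops at the remaining Eve vertices. Eve still wins, by $(*)$: she simulates $\tau$ and skips the loops it prescribes. A positional winning strategy in this arena gives one in the original arena.

**Reducing to five independent sets.** Take two copies of the arena, with every edge switching copies. This arena is bipartite and Eve wins it. By Proposition 7, she wins it positionally.

In the single arena, keep at each Eve vertex only the edges chosen at its two copies. Eve still wins, by remembering the parity of the number of moves. The graph induced on $V_E$ now has no loops and has out-degree at most two. Each of its nonempty finite subgraphs therefore has a vertex of degree at most four, so all its finite subgraphs are 5-colourable. By compactness, $V_E$ is a union of five independent sets.

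A second application of Proposition 7 proves Theorem A. ∎

## 6. Proof of Theorem B

Let $C=\mathbb N\times\{0,1\}$, and call $n$ the *level* of the letter $(n,b)$. For $z\in2^\omega$, let $U_z$ have vertex set $\mathbb N$ with the usual order, and edges $n\to n+1$ coloured $(n,z(n))$.

Put $L_z=L(U_z)$. A word is in $L_z$ exactly when, from some point on, it uses only letters $(n,z(n))$ and its level rises by at most one per step. For $Z\subseteq2^\omega$, put $W_Z=\bigcup_{z\in Z}L_z$.

**Lemma 8.** *If $Z$ is closed under changing finitely many bits and contains no nonempty perfect set, then $W_Z$ is $\varepsilon$-positional.*

*Proof.* Let $Q$ be the tree of a winning strategy. We claim that there is $q\in Q$ such that finitely many sets $L_z$, with $z\in Z$, cover all plays through $q$.

Suppose first that all levels occurring after some $q$ are below a fixed $N$. For plays through $q$, membership in $L_z$ depends only on $z|N$, and the claim follows. So assume that every node has extensions reaching arbitrarily high levels.

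Call a word *coherent* if its level rises by at most one per step and no level occurs with both bits. If every node had an extension adding an incoherent word, we could build a play with no coherent suffix. Such a play would be losing. So there is $q_0\in Q$ after which all added words are coherent.

Let $q_1$ extend $q_0$ by exactly one letter, of level $\ell$. For $q$ extending $q_1$, the levels $\ge\ell$ seen after $q_0$ form an interval starting at $\ell$. Each occurs with a single bit, so they define a binary string $z_q$.

A play $h$ through $q_1$ with unbounded levels likewise defines $z_h\in2^\omega$, with zeros below $\ell$. The play lies in some $L_z$ with $z\in Z$, and $z_h$ differs from $z$ in finitely many places. Hence $z_h\in Z$.

If every $q$ extending $q_1$ had two extensions with incompatible strings, repeated splitting would give a perfect set of sequences $z_h$ inside $Z$. So for some $q$, the strings of all extensions agree with a single $z_h\in Z$. Every play through $q$ then lies in $L_z$ for one of the $2^\ell$ sequences $z$ that agree with $z_h$ from $\ell$ on. This proves the claim.

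Finite unions of the $L_z$ are $\varepsilon$-positional, by Corollary 4 and Theorem A. Thus, in any $\varepsilon$-arena where Eve wins $W_Z$ from some vertex, she wins positionally from some vertex.

We finish with a standard argument [Kop]. Let $Y$ be the set of vertices from which Eve wins positionally. Well-order the positional strategies, and at each $v\in Y$ follow the least one that wins from $v$. Along a play from $Y$, this strategy's index never increases, so it stabilises. This gives one positional strategy that wins from all of $Y$ and stays in $Y$.

Outside $Y$, no Eve vertex has an edge into $Y$, and every Adam vertex has an edge avoiding $Y$. So the complement of $Y$ is an arena. If Eve won from a vertex outside $Y$, she would win in this smaller arena, and hence positionally from one of its vertices. Combining the two positional strategies would put that vertex in $Y$, a contradiction. ∎

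**The two objectives.** Call two sequences equivalent if they differ in finitely many bits. The classes are countable, so every nonempty perfect set meets continuum many of them.

Following Bernstein's construction, enumerate the nonempty perfect sets in order type $2^{\aleph_0}$. For each one, choose two classes that meet it and have not been chosen before. Let $Z_0$ be the union of the first choices, and let $Z_1$ be its complement. Both satisfy the hypotheses of Lemma 8.

Divide $\mathbb N$ into consecutive blocks of lengths $2,4,6,\dots$. Let $D\subseteq2^\omega$ consist of the sequences in which almost every block has two equal halves. By Lemma 8, both $W_{Z_0\cap D}$ and $W_{Z_1\cap D}$ are $\varepsilon$-positional. Their union is $W_D$.

**The arena.** The vertices are $\mathbb N$, with two edges $n\to n+1$, coloured $(n,0)$ and $(n,1)$. Adam owns the first half of each block and Eve owns the second. A play from $0$ is in $W_D$ exactly when its sequence of bits is in $D$. Eve wins by copying Adam.

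Suppose Eve has $k$ memory states, with possibly randomised moves and updates. Let Adam play uniformly at random. In the block of length $2n$, let $P_m(x)$ be the probability that Eve outputs $x\in\{0,1\}^n$ when she starts her half in state $m$. The two halves agree with probability at most
$$2^{-n}\sum_m\sum_xP_m(x)=k\,2^{-n}.$$
So she wins with probability zero. This proves Theorem B. ∎

## 7. Proof of Theorem C

**The characterisation.** For countable $U$, the objective $L(U)$ is clearly analytic and prefix-independent. It is $\varepsilon$-positional by Corollary 4.

Conversely, let $W\ne\emptyset$ have these three properties. View a tree $T$ for $W$ as a countable $C$-coloured graph. Consider the $\varepsilon$-arena with two vertices $v,v'$, one $\varepsilon$-edge $v\to v'$, and an edge $v'\to v$ of each colour. Subdividing each edge of $T$ makes it a graph over this arena, with the original vertices over $v$.

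Lemma 5, with $I=\{v\}$, gives a well-order of $T$ for which $L(T)\subseteq W$. Every word of $W$ labels a branch of $T$, so $L(T)=W$.

**High complexity.** Use the alphabet of nonempty binary strings. For an analytic set $B\subseteq2^\omega$, let $R_B$ consist of the sequences $u_0u_1\dots$ such that

- $|u_{t+1}|\le|u_t|+1$ for almost all $t$, and
- either $|u_{t+1}|\le|u_t|$ infinitely often, or the $u_t$ converge bitwise to a point of $B$.

If $B$ is Borel, so is $R_B$. The map $z\mapsto(z|1,z|2,\dots)$ continuously reduces $B$ to $R_B$. It therefore suffices to write $R_B$ as $L(U)$.

Let $T$ be a tree for $B$. The vertices of $U$ are the sequences $(d_j,b_j,f_j)_{j<n}$ over $\mathbb N\times\{0,1\}\times\mathbb N$ such that, for each $j<n$,
$$d_0,\dots,d_j\le n\implies(b_0\dots b_j,\ f_0\dots f_j)\in T.$$
This set is prefix-closed. Each nonempty vertex receives an edge from its parent, coloured $b_0\dots b_{n-1}$. Order the vertices by length, then lexicographically.

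Along a run, the length rises by at most one per step. If it eventually always rises, each coordinate stabilises, and the limit gives a branch of $T$. Hence $L(U)\subseteq R_B$.

Conversely, take a word of $R_B$ and discard a suitable prefix. Suppose the length fails to rise infinitely often. At those steps the order imposes no constraint. On each finite stretch between them, take $d_0$ strictly decreasing and larger than all lengths in the stretch. This gives a run.

Otherwise $u_t\to z\in B$, with some witness $f$. Choose $N_j$ so that bit $j$ of $u_t$ equals $z(j)$ for all $t\ge N_j$. At time $t$, use the bits of $u_t$, the witness $f$, and
$$d_j=\max_{t'\le N_j}|u_{t'}|+\max(N_j-t,0).$$
If $d_j\le|u_t|$, then $t\ge N_j$, so these are vertices of $U$. Each triple is nonincreasing in time, so they give a run. ∎

## 8. Proof of Theorem D

Following [CO2], a strategy with memory $M$ chooses its move from the current vertex and a state in $M$. It updates the state on each coloured edge and leaves it unchanged on $\varepsilon$-edges. It is *chromatic* if the update depends only on the state and the colour. An objective has *(chromatic) memory at most $k$* if such strategies with $k$ states suffice in every $\varepsilon$-arena won by Eve.

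We may assume that both objectives are nonempty. In Steps 1 and 2, $W$ denotes either one, and $M$ is a memory set of the corresponding size.

**Step 1: ordering a tree.** Let $H$ be a rooted $C$-coloured tree whose branches all have colour words in $W$.

Build an arena with Adam vertices $x$ and $\hat x$ for each $x\in H$, and an Eve vertex for each nonempty $S\subseteq H$. Each edge $x\to y$ of $H$ gives an edge $x\to\hat y$ of the same colour. There are $\varepsilon$-edges $\hat y\to S$ and $S\to y$ whenever $y\in S$. Each $x$ also has an edge to a winning ray.

Eve wins from the root by always returning from $\hat y$ to $y$. Fix a winning strategy with memory $M$, chromatic in case 1. Let $\mu(x)$ be its state after Adam walks from the root to $x$ using only singletons $S$.

Well-order each class $\mu^{-1}(m)$ as in Lemma 5, using Eve's choice function in state $m$. At $\hat y$ in state $m=\mu(y)$, Adam can then make Eve choose any $x\le y$ in this class, by offering the final segment that starts at $x$. The memory state does not change. Hence every run of $H$, with comparisons made within classes, has its colour word in $W$.

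**Step 2: making the class depend only on colours.** We choose $H$, a map $m:C^*\to M$, and countable sets $X_u\subseteq\mu^{-1}(m(u))$, such that every $w\in W$ labels a branch $x_0x_1\dots$ with $x_t\in X_{w|t}$.

In case 1, take a tree for $W$ as $H$. Let $X_u$ be its nodes over $u$, and let $m(u)$ be the state of the chromatic memory after reading $u$.

In case 2, we use the method of Martin's proof of analytic determinacy [Mar]. Since $W$ is coanalytic, there are linear orders $<_u$ on $\{0,\dots,|u|-1\}$, extending one another as $u$ grows, such that $w\in W$ exactly when $\bigcup_n<_{w|n}$ is a well-order. Since $W$ is also analytic, the boundedness theorem bounds these order types by a countably infinite ordinal $\eta$ (see [Kec, Kan]).

Let $\kappa$ be measurable. Let $H$ be the tree of pairs $(u,f)$, where $f$ embeds $<_u$ into $\kappa$. Its branches have colour words in $W$. For fixed $u$, the map $f$ is determined by its range, so $\mu(u,f)$ is a finite colouring of the $|u|$-element subsets of $\kappa$.

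By Rowbottom's theorem [Kan], a normal measure on $\kappa$ contains a homogeneous set for each such colouring. Intersect these countably many sets, and let $Y$ consist of the first $\eta$ elements of the intersection. Put
$$X_u=\{(u,f)\in H:\operatorname{range}f\subseteq Y\},$$
and let $m(u)$ be the common value of $\mu$ on $X_u$. For $w\in W$, an embedding of its well-order into $Y$ gives the required branch.

**Step 3: selecting a strategy.** Take these data $(H_i,M_i,\mu_i,m_i,X^i_u)$ for $i=1,2$. Put $M=M_1\times M_2$ and $m=(m_1,m_2)$. Let $\tau$ win $W_1\cup W_2$ in an $\varepsilon$-arena with vertex set $V$.

Let $G$ have vertex set $V\times M$. Each arena edge $v\to v'$ gives all edges $(v,n)\to(v',n')$, with $n=n'$ required for $\varepsilon$-edges. Over $(v,(n_1,n_2))$, put the ordered sum
$$\mu_1^{-1}(n_1)+\mu_2^{-1}(n_2).$$
Over a coloured edge, put the edges of $H_1$ and $H_2$ of that colour between the two fibres. Over an $\varepsilon$-edge, put all edges $x\to x$. A run eventually stays in one $H_i$. By Step 1, every accepted path is winning.

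Lift each finite play $q$ consistent with $\tau$ to $G$, by recording $m(\mathrm{col}(q|t))$ at time $t$. Put $X_q=X^1_{\mathrm{col}(q)}\cup X^2_{\mathrm{col}(q)}$. Step 2 gives (H), so Theorem 1 yields a selection $s(v,n)$.

Eve starts in the state that $m$ assigns to the empty word. At $v$ in state $n$, she plays $\tau(s(v,n))$. After any edge $e$ from $v$, she updates her state to $m(\mathrm{col}(s(v,n)e))$.

Since $m(\mathrm{col}(s(v,n)))=n$, this update is trivial on $\varepsilon$-edges. In case 1 it is the product of the two chromatic updates. By Theorem 1, every resulting play is accepted. So this strategy wins with $k_1k_2$ states. ∎

## 9. What remains open

I do not know whether the measurable cardinal can be removed from Theorem D(2). The results also leave open the union problem for determined objectives outside the three cases of Theorem A. Finally, they do not settle the neutral letter conjecture [Ohl], which asks whether positionality implies $\varepsilon$-positionality. Theorem A does not depend on it.
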